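# The David–Semmes theorem in Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an Ahlfors $k$-regular set in an arbitrary Carnot group. We prove that $E$ has big pieces of Lipschitz images of subsets of $\mathbb R^k$ if and only if it satisfies a square Carleson condition for $\beta$-numbers. We also prove that this holds if and only if every $C^2$ Calderón–Zygmund kernel that is odd on the horizontal layer is bounded on $L^2(E)$. In the Heisenberg groups $\mathbb H^n$, for all $1\le k\le n$, these conditions are equivalent to the stratified geometric lemma with exponent $4$, and to a corona decomposition by intrinsic Lipschitz graphs. In contrast, the geometric lemma for horizontal planes fails with any prescribed exponent in a suitable group of step two.

## 1. Introduction

David and Semmes [DS1] proved that three properties of an Ahlfors regular subset of Euclidean space are equivalent: big pieces of Lipschitz images, a Carleson condition for flatness, and $L^2$ boundedness of singular integrals. The papers [FPZ, CFZ] work towards such a theory for low-dimensional sets in Heisenberg groups. We prove the equivalence in every Carnot group, for sets modelled on $\mathbb R^k$.

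### 1.1. Definitions

Write a Carnot group in exponential coordinates as $G=V_1\oplus\dots\oplus V_s$, with $p=p_1+\dots+p_s$ and $p^{-1}=-p$. The map $\delta_tp=\sum t^jp_j$ is an automorphism for every real $t\ne0$, and $\pi p=p_1$ is a homomorphism onto $V_1$. Fix a Euclidean norm $|\cdot|$ that makes the layers orthogonal. The symbol $\operatorname{dist}$ always denotes Euclidean distance.

Let $d$ be the Carnot–Carathéodory metric and $\|p\|=d(0,p)$. Then $|\pi p|\le\|p\|$, with equality on $V_1$. The gauge
$$\rho(p)=\Big(\sum_j|p_j|^{2(s!)/j}\Big)^{1/(2(s!))}$$
is smooth away from $0$ and comparable to $\|p\|$.

Fix an integer $1\le k\le\dim V_1$. A closed set $E\subset G$ is *$k$-regular* if $\mu=\mathcal H^k|_E$ satisfies $\mu(B)\sim r^k$ for every ball $B$. Here and below, "every ball $B$" means every closed ball centred on $E$ with finite radius $r\le\operatorname{diam}E$.

A $k$-regular set is *uniformly rectifiable* (UR) if there are $c,L>0$ with the following property. For every ball $B$ there are $A\subset B_{\mathbb R^k}(0,r)$ and an $L$-Lipschitz map $f:A\to E\cap B$ with $\mu(f(A))\ge cr^k$.

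A function $a(x,t)\ge0$ is *Carleson* if $\int_B\int_0^ra(x,t)\frac{dt}t\,d\mu(x)\lesssim r^k$ for every ball $B$. Define
$$\beta(x,r)^2=\inf_W\ r^{-k}\int_{B(x,r)}\operatorname{dist}\big(\delta_{1/r}(x^{-1}y),W\big)^2\,d\mu(y),$$
where $W$ ranges over all affine $k$-planes in $V_1$.

A kernel $K\in C^2(G\setminus\{0\})$ is *admissible* if
$$\sup_{r>0}\|r^kK\circ\delta_r\|_{C^2(\{1\le\rho\le2\})}<\infty\qquad\text{and}\qquad K(-v)=-K(v)\quad(v\in V_1\setminus\{0\}).$$
It is *bounded on $E$* if the operators $g\mapsto\int_{d(x,y)>\varepsilon}K(x^{-1}y)g(y)\,d\mu(y)$ are bounded on $L^2(\mu)$ uniformly in $\varepsilon>0$. The cancellation condition holds for odd kernels, for horizontally odd kernels, and for kernels that vanish on $V_1$. Two examples are
$$\mathcal R(p)=\frac{\pi p}{\rho(p)^{k+1}},\qquad N(p)=\sum_{j\ge2}\frac{|p_j|^2}{\rho(p)^{2j+k}}.$$

A *horizontal $k$-plane* is a left coset of a $k$-dimensional abelian subalgebra contained in $V_1$.

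### 1.2. Previous results

**Geometry.** Bate, Hyde and Schul [BHS] characterized UR metric spaces by a Gromov–Hausdorff bilateral weak geometric lemma and by corona decompositions. Their list contains no square function or singular integral condition. For $k=1$, Li [Li] proved a traveling salesman theorem in every Carnot group, with stratified $\beta$-numbers and exponent $2s$.

In $\mathbb H^n$, Fässler, Pinamonti and Zambanini [FPZ], refining work of Hahlomaa, gave Carleson conditions that imply a corona decomposition by intrinsic Lipschitz graphs, and hence UR. Chen, Fässler and Zambanini [CFZ] showed that these conditions characterize the corona decomposition. Neither paper shows that they follow from UR. For intrinsic Lipschitz graphs, [CFZ] proves a geometric lemma with exponent $4$ when $k\in\{1,n\}$. For $1<k<n$ its exponent depends on $k$, and is $32$ when $k=2$.

**Singular integrals.** Fässler and Orponen [FO] proved boundedness on regular curves in $\mathbb H^1$ for smooth odd kernels, for smooth horizontally odd kernels, and for $N$. Nonnegative kernels of this kind were introduced by Chousionis and Li [CL]. Chousionis, Li and Zhang [CLZh] proved that boundedness of $N$ characterizes $1$-dimensional UR sets in $\mathbb H^1$. In general Carnot groups, Chousionis, Li and Zimmerman [CLZi] treated general kernels on $C^{1,\alpha}$ curves. The study of $k$-dimensional singular integrals in $\mathbb H^n$ for all $k\le n$ is proposed in [FPZ].

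### 1.3. New results

**Theorem A.** *Let $E$ be a $k$-regular set in a Carnot group. The following are equivalent, with quantitative control of the constants.*

- (a) *$E$ is uniformly rectifiable.*
- (b) *$\beta^2$ is Carleson.*
- (c) *Every admissible kernel is bounded on $E$.*

The proof of (c)$\Rightarrow$(a) uses only $N$ and smooth odd kernels. Odd kernels alone do not suffice: they are bounded on the centre of $\mathbb H^n$, which is $2$-regular and purely unrectifiable. In (a)$\Rightarrow$(c), the class $C^2$ cannot be replaced by $C^{1,\alpha}$ with $\alpha<1$, by examples of Zhang [Z].

In $\mathbb H^n$, with points $p=(z,t)$, define
$$\widehat\beta(x,r)^4=\inf_{\mathbb V}\ r^{-k}\int_{B(x,r)}\Big[\Big(\frac{\operatorname{dist}(\pi y,\pi\mathbb V)}r\Big)^2+\Big(\frac{d(y,\mathbb V)}r\Big)^4\Big]d\mu(y),$$
where $\mathbb V$ ranges over horizontal $k$-planes. By Jensen's inequality, $\widehat\beta$ dominates the coefficients $\widehat\beta_{2,\mathcal V_k}$ and $\beta_{2,\mathcal V_k}$ of [CFZ].

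**Theorem B.** *Let $1\le k\le n$ and let $E\subset\mathbb H^n$ be $k$-regular. The following are equivalent.*

1. *$E$ is uniformly rectifiable.*
2. *$\widehat\beta^{\,4}$ is Carleson.*
3. *$E$ has a corona decomposition by intrinsic Lipschitz graphs, in the sense of* [FPZ, CFZ].

*If $k=n$, they are also equivalent to the boundedness on $E$ of the single nonnegative kernel $t^2/\|p\|^{n+4}$.*

In particular, intrinsic Lipschitz graphs satisfy the geometric lemma with exponent $4$ in every dimension $k\le n$. Already for $k=n=1$ this exponent cannot be lowered; see [CFZ, §1.1].

The planes $W$ in the definition of $\beta$ need not be abelian. The next theorem shows that this is necessary: Li's theorem, with horizontal planes and an exponent depending only on the step, does not extend to dimension two. Put
$$\beta_{\rm hor}(x,r)=\inf_{\mathbb V}\ r^{-k-1}\int_{B(x,r)}d(y,\mathbb V)\,d\mu(y),$$
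where $\mathbb V$ ranges over horizontal $k$-planes.

**Theorem C.** *For every $1\le q<\infty$ there are a Carnot group of step two and a compact $2$-regular UR subset for which $\beta_{\rm hor}^{\,q}$ is not Carleson.*

We record two further consequences.

**Corollary D.** *In any Carnot group, a smooth $(-1)$-homogeneous kernel that is bounded on every horizontal line is bounded on every regular curve.*

This is asked for $\mathbb H^1$ in [FO, Question 1]. In that group it can also be deduced from the theorems of [FO] by splitting the kernel according to parity. The counterexamples in [CLZh, Z] use nonsmooth kernels.

Let $(\mathrm R_k)$ be the following Euclidean statement: a $k$-regular measure with $L^2$-bounded $k$-dimensional Riesz transform is UR, quantitatively.

**Corollary E.** *Assume $(\mathrm R_k)$. Then a $k$-regular set in a Carnot group is UR if and only if $\mathcal R$ and $N$ are bounded on it.*

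The statement $(\mathrm R_1)$ follows from the curvature method of [MMV]. For $k\ge2$ we need $(\mathrm R_k)$ in codimension greater than one, where a solution of the Riesz transform problem has been announced in the preprint [OA]. Nothing else in this paper depends on that preprint.

**Method.** Lipschitz maps from subsets of $\mathbb R^k$ into $G$ need not have Lipschitz extensions, but their restrictions to lines do. The method of rotations therefore reduces (a)$\Rightarrow$(c) to an estimate on curves. We prove that estimate by a second-order expansion of the endpoint map (§§3–4). For the other implications we attach to $E$ a family of regular measures in a Euclidean space, and transfer $\beta$-numbers and singular integrals between $E$ and these models (§5).

## 2. Tools

Implicit constants may depend on $G$, $k$, the regularity constant, and the constants in the hypothesis under consideration. All our flatness coefficients are bounded. Hence enlarging balls or scales by a fixed factor does not affect Carleson conditions. We write $\mathcal M$ for the Hardy–Littlewood maximal operator.

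**Dyadic cubes** ([Ch]; see also [CFZ, §6.1]). There are nested partitions $\mathcal D_j$ of $E$ and constants $C_1\ge1$ and $c,\eta>0$ with the following properties. Each $Q\in\mathcal D_j$ has $\operatorname{diam}Q\le C_12^{-j}$ and contains $E\cap B(x_Q,c2^{-j})$ for some $x_Q\in Q$. Moreover,
$$\mu\{x\in Q:d(x,E\setminus Q)\le t2^{-j}\}\lesssim t^\eta\mu(Q)\qquad(t>0).\tag{2.1}$$
If $E$ is bounded, the first partition is $\{E\}$ and has $2^{-j}\sim\operatorname{diam}E$. Cubes are labelled by their generation.

**Bi-Lipschitz pieces** ([Sch, Corollary 1.2]; see [BHS, §1.2]). In the definition of UR, one may take $A$ compact and $f$ bi-Lipschitz, with uniform constants.

**The Euclidean theorem** ([DS1, DS2]). For a $k$-regular measure $\sigma$ in a Euclidean space, the following are quantitatively equivalent:

- $\sigma$ is UR.
- $\beta_\sigma(\xi,t)^2=\inf_Wt^{-k-2}\int_{B(\xi,t)}\operatorname{dist}(\zeta,W)^2d\sigma(\zeta)$ is Carleson, where $W$ ranges over affine $k$-planes.
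- Every odd kernel $H$ with $|\nabla^jH(\xi)|\le C_j|\xi|^{-k-j}$ for all $j\geq 0$ is bounded on $L^2(\sigma)$.
- For each $\varepsilon>0$ there is $L$ such that every ball of radius $r$ is covered, up to $\sigma$-measure $\varepsilon r^k$, by an $L$-Lipschitz image of $B_{\mathbb R^k}(0,r)$.

**The $T1$ theorem** ([DJS]). A kernel $\kappa$ on a $k$-regular space is *standard* if $|\kappa(x,y)|\lesssim d(x,y)^{-k}$ and
$$|\kappa(x,y)-\kappa(x',y)|+|\kappa(y,x)-\kappa(y,x')|\lesssim\frac{d(x,x')}{d(x,y)^{k+1}}\qquad\text{when }d(x,x')\le\tfrac12d(x,y).$$
Suppose that $\kappa$ is standard and vanishes unless $d(x,y)$ lies in some compact subset of $(0,\infty)$. Suppose also that $\kappa$ and its transpose satisfy
$$\int_B\Big|\int_{B(x,r)}\kappa(x,y)\,d\mu(y)\Big|\,d\mu(x)\lesssim r^k\quad\text{for every ball $B$ of radius $r$.}\tag{2.2}$$
Then the associated operator $T$ is bounded on $L^2$, with a bound independent of that compact set. By Cotlar's inequality, so is its maximal truncation.

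To see that (2.2) gives the usual hypotheses, note that $\int_{d(x,y)>r}\kappa(x,y)\,d\mu(y)$ has bounded oscillation on $B$. Thus $T1\in\mathrm{BMO}$, and likewise for the transpose. For a normalized bump $\phi$ on $B$ we have $T\phi(x)=\phi(x)\int_{B(x,r)}\kappa(x,y)\,d\mu(y)+O(1)$, which gives weak boundedness.

Group multiplication is locally Lipschitz in the Euclidean norm, and $|p|\lesssim\|p\|$ for bounded $p$. After rescaling, it follows that $K(x^{-1}y)$ is standard whenever $K$ is admissible.

We also need a variant of the John–Nirenberg lemma in [DS2, Part IV].

**Lemma 2.1.** *Let $\varphi_j$ be Borel functions on $E$, all but finitely many zero. Assume $|\varphi_j|\lesssim1$, and $\operatorname{osc}_Q\varphi_j\lesssim2^{j-n}$ for $Q\in\mathcal D_n$ and $n\ge j$. Put $U_J=\sup_{n\ge J}|\sum_{j=J}^n\varphi_j|$. Suppose that*
$$\mu\{x\in R:U_J(x)\le M\}\ge c\mu(R)\quad\text{for all $J$ and all $R\in\mathcal D_J$.}$$
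*Then $\int_RU_J\,d\mu\lesssim_{c,M}\mu(R)$ for all such $J$ and $R$.*

*Proof.* Let $X<\infty$ be the supremum of $\mu(R)^{-1}\int_RU_J\,d\mu$. Fix $R\in\mathcal D_J$ and put $S_n=\sum_{j=J}^n\varphi_j$. Stop at the first cubes $Q\in\mathcal D_n$, $n\ge J$, inside $R$ on which $|S_n|>M$ everywhere. These cubes have total measure at most $(1-c)\mu(R)$.

The oscillation of $S_n$ on cubes of $\mathcal D_n$ is bounded, so $|S_n|\le M+C$ before stopping. Hence $U_J\le M+C$ outside the stopping cubes, and $U_J\le M+C+U_n$ on a stopping cube of generation $n$. Therefore $X\le M+C+(1-c)X$. ∎

## 3. Singular integrals along Lipschitz curves

For $b\in L^\infty([0,1];V_1)$, let $\mathcal E(b)=\gamma(1)$, where $\gamma$ is the horizontal curve with $\gamma(0)=0$ and $(\pi\gamma)'=b$. Using Fourier coefficients on $[0,1]$, put
$$\Omega(b)^2=\sum_{n\ne0}|n|^{-1/4}|\hat b(n)|^2.$$

**Lemma 3.1.** *There are finitely many polynomials $q_\alpha$ with $\int_0^1q_\alpha=0$, and polynomial maps $P_\alpha:V_1\to\operatorname{Hom}(V_1,V_1\oplus\dots\oplus V_s)$, with the following property. If $|b|\le L$ and $v=\int_0^1b$, then*
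$$\mathcal E(b)=v+\sum_\alpha P_\alpha(v)\int_0^1q_\alpha b+O_L\big(\Omega(b)^2\big).$$

*Proof.* Let $X_i$ be a left-invariant horizontal frame. If $P$ is a polynomial on $G$ of homogeneous degree $j\ge1$, then
$$P(\gamma(t))=\sum_i\int_0^t(X_iP)(\gamma(\tau))\,b_i(\tau)\,d\tau,$$
and $X_iP$ has homogeneous degree $j-1$. Iterating, we see that each coordinate of $\mathcal E(b)$ is a linear combination of iterated integrals $\int_{0<\tau_1<\dots<\tau_j<1}b_{i_1}(\tau_1)\cdots b_{i_j}(\tau_j)\,d\tau$.

Write $b=v+w'$ with $w(0)=w(1)=0$. Then $\hat w(n)=\hat b(n)/(2\pi in)$ for $n\ne0$, and $\hat w(0)=-\sum_{n\ne0}\hat w(n)$. With $\langle n\rangle=1+|n|$, Cauchy–Schwarz gives
$$\|w\|_\infty\le\sum_n\langle n\rangle^{1/8}|\hat w(n)|\lesssim\Omega(b).\tag{3.1}$$

Substitute $b=v+w'$ in the iterated integrals, and integrate out the variables that carry a factor $v$. Each resulting term is a monomial in $v$ times an integral
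$$I=\int_{0<\tau_1<\dots<\tau_l<1}q(\tau_1,\dots,\tau_l)\,w'_{i_1}(\tau_1)\cdots w'_{i_l}(\tau_l)\,d\tau,$$
where $q$ is a polynomial independent of $b$.

The terms with $l=0$ add up to $\mathcal E(v)=v$. The terms with $l=1$ have the stated linear form, because $\int qw'=\int(q-\int q)b$.

Suppose $l\ge3$. With the other variables fixed, $(\tau_1,\tau_3)$ ranges over a rectangle. Integrating by parts in both variables gives $|I|\lesssim_L\|w\|_\infty^2$.

Suppose $l=2$, and put $\tilde q(\tau)=q(\tau,\tau)$. Integrate by parts in $\tau_1$, and then in $\tau_2$ in the remaining double integral. This gives
$$I=\int_0^1\tilde q\,w_{i_1}w'_{i_2}+O(\|w\|_\infty^2).$$
The Fourier coefficients of $\tilde q$ are $O(\langle n\rangle^{-1})$. By Young's inequality and (3.1),
$$\big\|\langle n\rangle^{1/8}\widehat{\tilde qw_{i_1}}\big\|_{\ell^2}\le\big\|\langle n\rangle^{1/8}\hat{\tilde q}\big\|_{\ell^2}\,\big\|\langle n\rangle^{1/8}\hat w\big\|_{\ell^1}\lesssim\Omega(b).$$
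Parseval's identity and Cauchy–Schwarz now give $|I|\lesssim\Omega(b)^2$. ∎

The next proposition is a Carnot group version of the theorem of Coifman, David and Meyer [CDM]. The idea of verifying $T1$ conditions through a square function goes back to Jones [J2].

**Proposition 3.2.** *Let $\gamma:\mathbb R\to G$ be $L$-Lipschitz, and put*
$$D(x,h)=\delta_{1/h}\big(\gamma(x)^{-1}\gamma(x+h)\big),\qquad h\ne0.$$
*Let $\Psi_h:G\to\mathbb C$ be a family of functions, continuously differentiable in $h\neq0$, such that*
$$\|\Psi_h\|_{C^2}\le1,\qquad\|h\,\partial_h\Psi_h\|_\infty\le1,\qquad\Psi_h=\Psi_{-h}\ \text{ on }V_1.$$
*Assume that $\Psi_h=0$ for $|h|$ outside a compact subset of $(0,\infty)$. Then the operator*
$$Sg(x)=\int\Psi_h(D(x,h))\,g(x+h)\,\frac{dh}h$$
*and its maximal truncation are bounded on $L^2(\mathbb R)$, with norms depending only on $G$ and $L$.*

*Proof.* We have $\|D\|\le L$. Moving $x$ or $x+h$ by $\varepsilon|h|$, where $\varepsilon\le\frac12$, multiplies $D$ by a group element of norm $O(\varepsilon)$ and dilates it by a factor $1+O(\varepsilon)$. So $D$ changes by $O(\varepsilon)$ in the Euclidean norm, and the kernel of $S$ is standard.

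Next, $D(x+h,-h)=-\delta_{-1}D(x,h)$, and $-\delta_{-1}$ is an orthogonal map that fixes $V_1$. Thus the transpose of $S$ has the same form as $S$, with the functions $p\mapsto-\Psi_{-h}(-\delta_{-1}p)$. The hypotheses are invariant under translation and scaling. By (2.2), it suffices to prove
$$\Big|\int g(x)\int_{|h|<1}\Psi_h(D(x,h))\,\frac{dh}h\,dx\Big|\lesssim1\qquad\text{whenever }|g|\le1_{[-1,1]}.\tag{3.2}$$

*Expansion.* Let $a=(\pi\gamma)'1_{[-2,2]}$. For $|x|,|h|\le1$ we have $D(x,h)=\mathcal E(a(x+h\,\cdot))$, for either sign of $h$.

For functions $\psi$ and $b$ on $\mathbb R$, write $\psi_hb(x)=\int\psi(\tau)b(x+h\tau)\,d\tau$. Let $\phi=\frac121_{[-1,1]}$ and $u_h=\phi_ha$, so that $u_h=u_{-h}$. Put $\psi^\alpha=q_\alpha1_{[0,1]}$. Add an index $\alpha=0$, with $\psi^0=1_{[0,1]}-\phi$ and with $P_0$ the inclusion of $V_1$. Each $\psi^\alpha$ has compact support, bounded variation and mean zero. Hence
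$$|\widehat{\psi^\alpha}(\xi)|\lesssim\min(|\xi|,|\xi|^{-1}).\tag{3.3}$$
Set
$$A_h^\alpha=\psi_h^\alpha a,\qquad e(x,h)=\Omega(a(x+h\,\cdot))^2+\sum_\alpha|A^\alpha_h(x)|^2\lesssim1.$$
The mean of $a(x+h\,\cdot)$ on $[0,1]$ is $u_h+A_h^0$. Lemma 3.1 therefore gives $D=u_h+\sum_\alpha P_\alpha(u_h)A^\alpha_h+O(e)$. By Taylor's formula,
$$\Psi_h(D)=\Psi_h(u_h)+\sum_\alpha M_h^\alpha A_h^\alpha+O(e),\qquad M_h^\alpha=d\Psi_h(u_h)\,P_\alpha(u_h).$$
The term $\Psi_h(u_h)$ is even in $h$, so it contributes zero to (3.2).

*The error term.* The $n$-th Fourier coefficient of $a(x+h\,\cdot)$, as a function of $x$, is obtained from $a$ by a multiplier $m_n(h\xi)$ with $|m_n(\xi)|=|\sin\pi\xi|/(\pi|\xi-n|)$. Splitting the integral at $|\xi|=|n|/2$ shows that $\int|m_n(\xi)|^2\frac{d\xi}{|\xi|}\lesssim|n|^{-1}$ for $n\ne0$. Plancherel's theorem and (3.3) give
$$\iint e(x,h)\,dx\,\frac{dh}{|h|}\lesssim\Big(1+\sum_{n\ne0}|n|^{-5/4}\Big)\|a\|_2^2\lesssim1.$$

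*The linear terms.* Fix $\alpha$ and omit it. Let $\|\cdot\|_+$ and $\|\cdot\|_-$ be the seminorms of $\dot H^{1/2}(\mathbb R)$ and $\dot H^{-1/2}(\mathbb R)$. From the formula $\|b\|_+^2=c\iint|b(x)-b(y)|^2|x-y|^{-2}dx\,dy$ we get
$$\|b_1b_2\|_+\le\|b_1\|_\infty\|b_2\|_++\|b_2\|_\infty\|b_1\|_+.$$
The same formula gives $\|M_h\|_+\lesssim\|u_h\|_+$, since $M_h$ is a Lipschitz function of $u_h$. The functions $\phi_hg$, $M_h$ and $A_h$ are uniformly bounded. Writing $g=\phi_hg+(g-\phi_hg)$, we obtain
$$\Big|\int gM_hA_h\,dx\Big|\le\|(\phi_hg)M_h\|_+\|A_h\|_-+\|g-\phi_hg\|_-\|M_hA_h\|_+\lesssim X_hY_h,$$
where
$$X_h=\|\phi_hg\|_++\|\phi_ha\|_++\|\psi_ha\|_+,\qquad Y_h=\|\psi_ha\|_-+\|g-\phi_hg\|_-.$$
The multipliers in $X_h$ are $O((1+|h\xi|)^{-1})$, and those in $Y_h$ are $O(\min(1,|h\xi|))$. By Plancherel's theorem,
$$\int|h|\,X_h^2\,\frac{dh}{|h|}+\int|h|^{-1}Y_h^2\,\frac{dh}{|h|}\lesssim\|a\|_2^2+\|g\|_2^2\lesssim1.$$
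Cauchy–Schwarz gives $\int X_hY_h\frac{dh}{|h|}\lesssim1$, which completes the proof of (3.2). ∎

## 4. Proof that (a) implies (c)

Let $K$ be admissible. Choose $\chi_0\in C_c^\infty(\frac12,2)$ with $\sum_j\chi_0(2^jt)=1$ for $t>0$, and put $K_j=K\,\chi_0(2^j\rho)$.

Finite sums of consecutive $K_j$ are admissible with uniform bounds, and smooth and sharp truncations differ by $O(\mathcal Mg)$. We may therefore assume that $K$ has compact support in $G\setminus\{0\}$, provided our estimates do not depend on the support. Let $T_j$ be the operator on $L^2(\mu)$ with kernel $K_j(x^{-1}y)$, and put
$$T^\sharp g=\sup_{i\le n}\Big|\sum_{j=i}^nT_jg\Big|.$$

**Lemma 4.1.** *Let $A\subset\mathbb R^k$ be compact, let $f:A\to E$ be $L$-bi-Lipschitz, and put $F=f(A)$. Then $\|T^\sharp g\|_{L^2(\mu|_F)}\lesssim_L\|g\|_{L^2(\mu)}$ for every $g$ supported on $F$.*

*Proof.* The measure $\mu|_F$ is comparable to the image of Lebesgue measure on $A$, and $\rho(f(x)^{-1}f(y))\sim|x-y|$. Up to a maximal function, it thus suffices to bound
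$$\sup_{\varepsilon>0}\Big|\int_{A\setminus B(x,\varepsilon)}K(f(x)^{-1}f(y))\,g(y)\,dy\Big|$$
in $L^2(A)$, for $g\in L^2(A)$. In polar coordinates, this is at most $\frac12\int_{S^{k-1}}S_\theta^*g(x)\,d\mathcal H^{k-1}(\theta)$, where
$$S^*_\theta g(x)=\sup_{\varepsilon>0}\Big|\int_{|h|>\varepsilon,\ x+h\theta\in A}K\big(f(x)^{-1}f(x+h\theta)\big)\,g(x+h\theta)\,|h|^{k-1}dh\Big|.$$

Fix a line parallel to $\theta$ that meets $A$. Extend the restriction of $f$ to this line to an $L$-Lipschitz curve $\gamma:\mathbb R\to G$. To do so, use geodesics on the bounded gaps and constants on the unbounded ones. Choose $\chi_1\in C_c^\infty(0,\infty)$ such that $\chi_1(\rho(p))=1$ when $L^{-1}\le\|p\|\le L$, and set
$$\Psi_h(p)=\operatorname{sgn}(h)\,|h|^kK(\delta_hp)\,\chi_1(\rho(p)).$$
Since $K$ is odd on $V_1$, we have $\Psi_h=\Psi_{-h}$ on $V_1$. The other hypotheses of Proposition 3.2 hold up to a constant factor.

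When both points belong to $A$, the kernel of $S_\theta^*$ is exactly $\Psi_h(D)/h$. Hence $S_\theta^*$ is bounded on $L^2$ of the intersection of $A$ with each such line, uniformly. Fubini's theorem and Minkowski's inequality finish the proof. ∎

We now pass from the pieces $F$ to $E$. This is a version of David's big pieces principle [Da]. We give a proof because $F$ need not be regular.

Let $E$ be UR and put $\varphi_j=T_j1$. These functions are uniformly bounded and $O(2^j)$-Lipschitz. Let $U_J$ be as in Lemma 2.1. Fix $R\in\mathcal D_J$, and choose a bi-Lipschitz piece $F\subset R$ with $\mu(F)\ge2c\mu(R)$.

Let $Q_i\in\mathcal D_{j_i}$ be the maximal descendants of $R$ with $\mu(Q_i\cap F)<c\mu(Q_i)$. Their parents $\widehat Q_i$ satisfy the reverse inequality. The set $F'=R\setminus\bigcup_iQ_i$ is contained in the closed set $F$, and $\mu(F')\ge c\mu(R)$. Put
$$b_i=\frac{\mu(Q_i)}{\mu(\widehat Q_i\cap F)}\,1_{\widehat Q_i\cap F},\qquad g=1_{F'}+\sum_ib_i.$$
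We have $b_i\lesssim1_{\widehat Q_i}$, so $\int hb_i\,d\mu\lesssim\int_{Q_i}\mathcal Mh\,d\mu$ for every $h\ge0$. The cubes $Q_i$ are disjoint, and duality gives $\|g\|_2^2\lesssim\mu(R)$.

Now $1=1_{E\setminus R}+g+\sum_i(1_{Q_i}-b_i)$. Let $B_i=B(x_{Q_i},C2^{-j_i})$, with $C$ so large that $T_jb_i$ vanishes outside $B_i$ for $j>j_i$. Then
$$U_J\le\sum_{j\ge J}|T_j1_{E\setminus R}|+T^\sharp g+\sum_i\Big(\sum_{j\le j_i}|T_j(1_{Q_i}-b_i)|+\sum_{j>j_i}|T_j1_{Q_i}|+1_{B_i}T^\sharp b_i\Big).$$
We integrate over $F'$, using three estimates.

- By (2.1), $\int_R|T_j1_{E\setminus R}|\,d\mu\lesssim2^{\eta(J-j)}\mu(R)$ for $j\ge J$. Likewise $\int_{E\setminus Q_i}|T_j1_{Q_i}|\,d\mu\lesssim2^{\eta(j_i-j)}\mu(Q_i)$ for $j>j_i$.
- The function $1_{Q_i}-b_i$ has mean zero and vanishes outside $\widehat Q_i$. Hence $\|T_j(1_{Q_i}-b_i)\|_1\lesssim2^{j-j_i}\mu(Q_i)$ for $j\le j_i$.
- By Lemma 4.1 and Cauchy–Schwarz, $\int_FT^\sharp g\,d\mu\lesssim\mu(R)$ and $\int_{F\cap B_i}T^\sharp b_i\,d\mu\lesssim\mu(Q_i)$.

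Summing gives $\int_{F'}U_J\,d\mu\lesssim\mu(R)$. By Chebyshev's inequality and Lemma 2.1, $\int_RU_J\,d\mu\lesssim\mu(R)$ for every $R\in\mathcal D_J$.

When $2^{-J}\sim r$, we have
$$\int_{B(x,r)}K(x^{-1}y)\,d\mu(y)=\sum_{j\ge J}\varphi_j(x)+O(1).$$
So (2.2) holds. It also holds for the transpose, because $K(-p)$ is admissible. The $T1$ theorem gives (c). ∎

**Proof of Corollary D.** For $v\in V_1\setminus\{0\}$, homogeneity gives
$$K(tv)=\frac{K(v)-K(-v)}{2t}+\frac{K(v)+K(-v)}{2|t|}.$$
Boundedness on the line $\mathbb Rv$ forces $K(-v)=-K(v)$, so $K$ is admissible. A regular curve is UR, because every ball of radius $r$ contains a simple subarc of length comparable to $r$. Now apply (a)$\Rightarrow$(c). ∎

## 5. Euclidean models

Since the layers are orthogonal, $\beta^2=\beta_\pi^2+\nu^2$, where
$$\beta_\pi(x,r)^2=\inf_Wr^{-k-2}\int_{B(x,r)}\operatorname{dist}(\pi y,W)^2d\mu(y),\qquad\nu(x,r)^2=r^{-k}\int_{B(x,r)}\sum_{j\ge2}\frac{|(x^{-1}y)_j|^2}{r^{2j}}\,d\mu(y).$$
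Integrating in the scale gives
$$\int_{B(x,r/2)}N(x^{-1}y)\,d\mu(y)\lesssim\int_0^r\nu(x,t)^2\frac{dt}t\lesssim\int_{B(x,r)}N(x^{-1}y)\,d\mu(y).$$
Thus $\nu^2$ is Carleson if and only if
$$\int_B\int_BN(x^{-1}y)\,d\mu(y)\,d\mu(x)\lesssim r^k\quad\text{for every ball }B.\tag{V}$$
Condition (V) holds if $N$ is bounded on $E$, as one sees by testing on $1_B$. So each of (b) and (c) implies (V).

### 5.1. Pieces on which the projection is bi-Lipschitz

Call a nonempty compact set $F\subset E$ *projectable* if $|\pi x-\pi y|\ge\frac12d(x,y)$ for all $x,y\in F$. The next proof is a randomized form of Jones's coding argument [J1].

**Lemma 5.1.** *If* (V) *holds, every ball $B$ contains a projectable set $F$ with $\mu(F)\gtrsim r^k$.*

*Proof.* Call $j$ *bad* for $x\in E\cap B$ if some $y\in E\cap B$ satisfies
$$2^{-j-1}<d(x,y)\le2^{-j}\qquad\text{and}\qquad|\pi x-\pi y|<\tfrac12d(x,y).$$
The compact set $\{\frac12\le\|p\|\le1,\ |\pi p|\le\frac12\|p\|\}$ is disjoint from $V_1$, so $N$ is bounded below near it. For a bad $j$, it follows that $N(x^{-1}y')\gtrsim2^{jk}$ for all $y'\in B(y,c2^{-j})$, with a fixed $c\le\frac14$.

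These balls have bounded overlap as $j$ varies. Hence the number of bad indices for $x$ is $\lesssim\int_{3B}N(x^{-1}y')\,d\mu(y')$. By (V), there are a constant $M$ and a set $E_0\subset E\cap B$, with $\mu(E_0)\ge\frac12\mu(B)$, whose points have at most $M$ bad indices.

For each $j$, partition $E\cap B$ into Borel cells of diameter at most $2^{-j-1}$, so that at most $M'\lesssim1$ cells meet any ball of radius $2^{-j}$. Toss an independent fair coin for each cell of each generation. Keep $x\in E_0$ if the following holds for every $j$ that is bad for $x$: the generation-$j$ cell of $x$ shows heads, and all other generation-$j$ cells meeting $B(x,2^{-j})$ show tails.

Each $x\in E_0$ is kept with probability at least $2^{-MM'}$. So for some outcome the kept set has measure $\gtrsim r^k$.

Suppose two kept points satisfied $|\pi x-\pi y|<\frac12d(x,y)$. The corresponding $j$ would be bad for both, and their cells would be distinct. The cell of $y$ would then show both heads and tails, which is impossible. Hence the closure of the kept set is projectable. ∎

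### 5.2. The model of a projectable set

We complete $\pi F$ to a regular set by adding one sphere for each Whitney cube of $E\setminus F$. Related Euclidean constructions appear in [NTV].

Fix a projectable set $F$ and put $\ell(x)=d(x,F)$. Comparing with nearest points of $F$ gives
$$d(x,y)\le2|\pi x-\pi y|+3\ell(x)+3\ell(y)\qquad(x,y\in E).\tag{5.1}$$
The *Whitney cubes* are the maximal cubes $Q\in\mathcal D_j$ with $\ell_Q:=d(Q,F)\ge C_12^{-j}$. They partition $E\setminus F$ and satisfy
$$\operatorname{diam}Q\le\ell_Q,\qquad\mu(Q)\sim\ell_Q^k,\qquad\ell_Q\le\ell\le2\ell_Q\ \text{ on }Q.$$

Call distinct Whitney cubes $Q,Q'$ *neighbours* if $\frac14\le\ell_{Q'}/\ell_Q\le4$ and $|\pi x_Q-\pi x_{Q'}|\le\ell_Q+\ell_{Q'}$. By (5.1), the neighbours of $Q$ lie in $B(x_Q,C\ell_Q)$, so their number is bounded. We can therefore choose radii $r_Q\in[\ell_Q,2\ell_Q]$, one at a time, so that $|r_Q-r_{Q'}|\gtrsim\ell_Q$ whenever $Q$ and $Q'$ are neighbours.

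Define $\Phi:E\times S^k\to V_1\times\mathbb R^{k+1}$ by
$$\Phi(x,\theta)=(\pi x,0)\ \text{ if }x\in F,\qquad\Phi(x,\theta)=(\pi x_Q,r_Q\theta)\ \text{ if $x$ is in the Whitney cube }Q.$$
The *model* of $F$ is the measure $\sigma=\Phi_\#(\mu\otimes d\theta)$, where $d\theta$ is the uniform probability measure on $S^k$.

From now on write $\xi=\Phi(x,\theta)$, $\zeta=\Phi(y,\theta')$ and $\Delta(x,y)=d(x,y)+\ell(x)+\ell(y)$.

**Lemma 5.2.** *We have*
$$|\xi-(\pi x,0)|\lesssim\ell(x),\qquad|\xi-\zeta|\lesssim\Delta(x,y).\tag{5.2}$$
*Unless $x$ and $y$ lie in the same Whitney cube, we also have*
$$|\xi-\zeta|\gtrsim\Delta(x,y).\tag{5.3}$$
*The measure $\sigma$ is $k$-regular. All constants are independent of $F$.*

*Proof.* The bounds (5.2) follow directly from the definition of $\Phi$.

For (5.3), we first show that $|\xi-\zeta|\gtrsim\ell(x)+\ell(y)$. Suppose that one of the points lies in $F$, or that the sizes of the two cubes differ by a factor greater than $4$, or that the cubes are neighbours. Then the bound follows by comparing the lengths of the second components. In the remaining case, the first components differ by more than $\ell_Q+\ell_{Q'}$. Now (5.1) and (5.2) give $d(x,y)\lesssim|\xi-\zeta|$, which proves (5.3).

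The sphere of a Whitney cube $Q$ carries the uniformly distributed mass $\mu(Q)\sim r_Q^k$. By (5.3),
$$\sigma(B(\xi,t))\lesssim t^k+\mu(B(x,Ct))\lesssim t^k.$$
For the lower bound, let $t\le\operatorname{diam}\operatorname{supp}\sigma\lesssim\operatorname{diam}E$, and fix a large $C$. If $t\le C\ell(x)$, the sphere through $\xi$ contributes $\gtrsim t^k$. Otherwise (5.2) gives $\sigma(B(\xi,t))\ge\mu(B(x,ct))\gtrsim t^k$. ∎

Consider the following condition.

**(M)** *Condition* (V) *holds, and the models of all projectable subsets of $E$ are UR with uniform constants.*

We show that each of (b) and (c) implies (M), and that (M) implies both (a) and (b). Together with §4, this proves Theorem A.

The errors will be measured by
$$e_F(x,t)=t^{-k}\int_{B(x,t)\cap\{\ell\le t\}}\Big(\frac{\ell(y)}t\Big)^2d\mu(y).$$
This function is Carleson, uniformly in $F$. Indeed, by Fubini's theorem,
$$\int_B\int_0^re_F(x,t)\,\frac{dt}t\,d\mu(x)\lesssim\int_{2B\setminus F}\int_{\ell(y)}^\infty\Big(\frac{\ell(y)}t\Big)^2\frac{dt}t\,d\mu(y)\lesssim r^k.$$

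### 5.3. Proof that (b) implies (M)

Fix a small constant $c>0$. If $t<c\ell(x)$, then by (5.3) the ball $B(\xi,t)$ meets $\operatorname{supp}\sigma$ only in the sphere through $\xi$. So $\beta_\sigma(\xi,t)\lesssim t/\ell(x)$, and these scales contribute $O(1)$ to $\int\beta_\sigma(\xi,t)^2\frac{dt}t$.

If $t\ge c\ell(x)$, then $\zeta\in B(\xi,t)$ implies $\Delta(x,y)\le Ct$. Using the planes $W\times\{0\}$ and (5.2), we get
$$\beta_\sigma(\xi,t)^2\lesssim\beta_\pi(x,Ct)^2+e_F(x,Ct).$$

Integrate over $t<r$ and $\xi\in B(\Phi(x_0,\theta_0),r)$. The second case occurs only when $\ell(x)\lesssim r$, and then $x\in B(x_0,Cr)$ by Lemma 5.2. Hence $\beta_\sigma^2$ is Carleson, uniformly in $F$. The Euclidean theorem gives (M). ∎

### 5.4. Proof that (c) implies (M)

Let $H$ be a smooth odd kernel on $V_1\times\mathbb R^{k+1}$, as in the Euclidean theorem. Choose a smooth function $\chi$ that vanishes near $0$ and satisfies $\chi(|\pi p|/\rho(p))=1$ whenever $|\pi p|\ge\frac14\|p\|$. Then
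$$K_H(p)=H(\pi p,0)\,\chi\big(|\pi p|/\rho(p)\big)$$
is a smooth odd admissible kernel.

**Lemma 5.3.** *If $K_H$ is bounded on $E$, then $H$ is bounded on $L^2(\sigma)$, uniformly over all models $\sigma$.*

*Proof.* Let $H_\varepsilon$ be a smooth radial truncation of $H$ at distance $\varepsilon$. It suffices to bound $H_\varepsilon$ uniformly in $\varepsilon$.

On the support of $K_H$ we have $|\pi p|\sim\|p\|$. So the maximal truncation of $K_{H_\varepsilon}$ on $E$ is dominated by that of $K_H$ plus $C\mathcal M$. By Cotlar's inequality it is bounded on $L^2(\mu)$, uniformly in $\varepsilon$.

We regard all kernels as acting on $L^2(\mu\otimes d\theta)$. If $x\neq y$ are not in the same Whitney cube, we claim that
$$\Big|H_\varepsilon(\zeta-\xi)-K_{H_\varepsilon}(x^{-1}y)\,1_{\{d(x,y)>\ell(x)\}}\Big|\lesssim\frac{\ell(x)+\ell(y)}{\Delta(x,y)^{k+1}}.\tag{5.4}$$
Fix a small $c>0$, and suppose first that $\ell(x)+\ell(y)\ge c\Delta$. The first term is $O(\Delta^{-k})$ by (5.3). So is the second, since $d(x,y)>\ell(x)$ implies $\Delta\le4d(x,y)$.

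Otherwise $d(x,y)>\ell(x)$, and (5.1) gives $|\pi x-\pi y|\ge\frac14d(x,y)$. The second term is then $H_\varepsilon(\pi y-\pi x,0)$, and (5.4) follows from (5.2) and the mean value theorem.

The second kernel on the left of (5.4) acts on a function through its average over $S^k$. It is therefore controlled by the maximal truncation of $K_{H_\varepsilon}$. It vanishes when $x$ and $y$ lie in the same Whitney cube.

The operator with kernel $\ell(x)\Delta^{-k-1}$ is dominated by $\mathcal M$, and $\ell(y)\Delta^{-k-1}$ is its transpose. So the right side of (5.4) defines a bounded operator.

What remains is the kernel $H_\varepsilon(\zeta-\xi)$ for pairs in the same Whitney cube. This is a direct sum of odd singular integrals on round $k$-spheres, and these are uniformly bounded. ∎

Assume (c). For each $H$, Lemma 5.3 gives a bound that is uniform over all models. By the uniform boundedness principle, this bound is controlled by a fixed seminorm of $H$. The Euclidean theorem gives (M). ∎

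### 5.5. Proof that (M) implies (a) and (b)

Given a ball $B$, take $F\subset B$ from Lemma 5.1. The set $\pi F\times\{0\}$ has diameter at most $2r$ and $\sigma$-measure $\mu(F)\gtrsim r^k$. By the last condition in the Euclidean theorem, at least half of this measure is covered by the image of a map $h$ on $B_{\mathbb R^k}(0,r)$ with bounded Lipschitz constant. Restrict $h$ to $h^{-1}(\pi F\times\{0\})$ and compose with the $2$-Lipschitz inverse of $\pi|_F$. This proves (a).

For (b), it remains to show that $\beta_\pi^2$ is Carleson. Given $R\in\mathcal D_J$, take a projectable $F\subset R$ with $\mu(F)\gtrsim\mu(R)$.

If $x\in F$ and $y\in E\cap B(x,t)$, then $\ell(y)\le t$ and $\zeta\in B((\pi x,0),Ct)$. The projection to $V_1$ of any $k$-plane in $V_1\times\mathbb R^{k+1}$ lies in a $k$-plane of $V_1$. Thus (5.2) gives
$$\beta_\pi(x,t)^2\lesssim\beta_\sigma\big((\pi x,0),Ct\big)^2+e_F(x,t)\qquad(x\in F).$$
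Consequently
$$\int_F\int_0^{6C_12^{-J}}\beta_\pi(x,t)^2\,\frac{dt}t\,d\mu(x)\lesssim\mu(R).$$

Define $\varphi_j=\beta_\pi(x_Q,2C_12^{-j})^2$ on each $Q\in\mathcal D_j$. For $2^{-j-1}\le t\le2^{-j}$, inclusion of balls gives
$$\beta_\pi(x,t)^2\lesssim\varphi_j(x)\lesssim\beta_\pi(x,6C_1t)^2.$$
Hence $\int_F\sum_{j\ge J}\varphi_j\,d\mu\lesssim\mu(R)$. Apply Chebyshev's inequality and Lemma 2.1 to finitely many $\varphi_j$ at a time. We obtain $\int_R\sum_{j\ge J}\varphi_j\,d\mu\lesssim\mu(R)$ for every $R\in\mathcal D_J$. This proves (b) and completes the proof of Theorem A. ∎

**Proof of Corollary E.** Necessity follows from Theorem A. Conversely, suppose $\mathcal R$ and $N$ are bounded on $E$, and let $H(\xi)=\xi/|\xi|^{k+1}$.

On $\{\rho=1\}$ we have $1-|\pi p|\lesssim\sum_{j\ge2}|p_j|^2=N(p)$. By homogeneity, $|K_H-(\mathcal R,0)|\lesssim N$ everywhere. So $K_H$ is bounded on $E$. Lemma 5.3 and $(\mathrm R_k)$ give (M), and hence (a). ∎

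## 6. Heisenberg groups

In $\mathbb H^n$ the product is $(z,t)(z',t')=(z+z',t+t'+\frac12\omega(z,z'))$, where $\omega(z,z')=\langle Jz,z'\rangle$ and $J$ is the standard complex structure. Write $t(p)$ for the last coordinate of $p$. Put
$$\bar\nu(x,r)^2=r^{-k}\int_{B(x,r)}\nu(y,2r)^2\,d\mu(y).$$
By Fubini's theorem, (V) implies that $\bar\nu^2$ is Carleson.

**Lemma 6.1.** *Let $E\subset\mathbb H^n$ be $k$-regular, with $k\le n$. For every ball, $\widehat\beta^{\,4}\lesssim\beta_\pi^2+\bar\nu^2$. If $k=n$, then $\widehat\beta^{\,4}\lesssim\bar\nu^2$.*

*Proof.* Rescale so that the ball $B$ has radius $1$. Let $\varepsilon^2$ be the right side of the inequality being proved. Since $\widehat\beta$ is bounded, we may assume that $\varepsilon$ is small. Let $y=(z,t)$ and $y'=(z',t')$ be independent random points with law $\mu|_B/\mu(B)$. Then $\mathbb E\,t(y^{-1}y')^2\lesssim\varepsilon^2$.

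*Step 1: normalization.* By Chebyshev's inequality, choose $y_0\in E\cap B$ with $\mathbb E\,t(y_0^{-1}y)^2\lesssim\varepsilon^2$. For the first inequality of the lemma, require also that $\operatorname{dist}(\pi y_0,W)\lesssim\varepsilon$, where $W$ realizes $\beta_\pi$. Translate so that $y_0=0$. Then $|z|\le2$ and $\mathbb Et^2\lesssim\varepsilon^2$.

Let $\lambda_1\ge\dots\ge\lambda_{2n}$ be the eigenvalues of $\mathbb E\,z\otimes z$, with orthonormal eigenvectors $e_i$. Since $t(y^{-1}y')=t'-t-\frac12\omega(z,z')$, we get
$$\sum_{i,j}\lambda_i\lambda_j\,\omega(e_i,e_j)^2=\mathbb E\,\omega(z,z')^2\lesssim\varepsilon^2.\tag{6.1}$$

*Step 2: $\lambda_k\gtrsim1$.* Suppose that $\lambda_k\le\tau^2/(4n)$, where $0<\tau<1$. With probability at least $\frac12$, the point $z$ is then within $\tau$ of $\operatorname{span}(e_1,\dots,e_{k-1})$. The part of this neighbourhood with $|z|\le2$ splits into $O(\tau^{1-k})$ sets of diameter at most $\tau$. By Cauchy–Schwarz, $\mathbb P(|z-z'|\le\tau)\gtrsim\tau^{k-1}$. On the other hand,
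$$\mathbb P(|z-z'|\le\tau)\le\mathbb P\big(d(y,y')\le C\tau\big)+\mathbb P\big(|t(y^{-1}y')|>\tau^2\big)\lesssim\tau^k+\varepsilon^2\tau^{-4}.$$
This is a contradiction if we first fix $\tau$ small and then take $\varepsilon$ small.

*Step 3: an isotropic plane.* By (6.1) and Step 2, $|\omega(e_i,e_j)|\lesssim\varepsilon$ for $i,j\le k$. Define $e_1',\dots,e_k'$ inductively, by subtracting from $e_j$ its orthogonal projection onto $J\operatorname{span}(e_1',\dots,e_{j-1}')$. Then $|e_j'-e_j|\lesssim\varepsilon$, and $V=\operatorname{span}(e_1',\dots,e_k')$ is an isotropic $k$-plane.

*Step 4: $\sum_{j>k}\lambda_j\lesssim\varepsilon^2$.* This sum is the least mean square distance from $z$ to a $k$-dimensional linear subspace. For the first inequality of the lemma, the bound follows because $W$ passes within $C\varepsilon$ of $0$.

If $k=n$, we argue without $W$. In this case $V^\perp=JV$. For $j>n$, the vector $e_j$ is within $C\varepsilon$ of $V^\perp$, so $\sum_{i\le n}\omega(e_i,e_j)^2\gtrsim1$. Then (6.1) and Step 2 give $\lambda_j\lesssim\varepsilon^2$.

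*Conclusion.* Let $P$ be the orthogonal projection onto $V$. Steps 3 and 4 give $\mathbb E|z-Pz|^2\lesssim\varepsilon^2$. The set $\mathbb V=V\times\{0\}$ is a horizontal plane, and
$$(Pz,0)^{-1}(z,t)=\big(z-Pz,\ t-\tfrac12\omega(Pz,z-Pz)\big).$$
Hence $d(y,\mathbb V)^4\lesssim|z-Pz|^2+t^2$. Taking expectations finishes the proof. ∎

**Proof of Theorem B.** Conditions (1) and (2) are unchanged if $d$ is replaced by the Korányi metric used in [FPZ]. Theorem A and Lemma 6.1 give (1)$\Rightarrow$(2).

Condition (2) implies that $\beta_\pi^2$ is Carleson. It also implies the weak geometric lemma for horizontal planes. Indeed, suppose that every horizontal plane is at distance greater than $\varepsilon r$ from some point of $E\cap B(x,r)$. Then lower regularity gives $\widehat\beta(x,2r)^4\gtrsim\varepsilon^{k+4}$, so such pairs $(x,r)$ form a Carleson set. By [FPZ, Corollary 1.7], these two properties imply (3). The implication (3)$\Rightarrow$(1) is [FPZ, Corollary 1.8].

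Finally, let $k=n$, so that $N\sim t^2/\|p\|^{n+4}$. Condition (1) implies that $N$ is bounded, by Theorem A. Boundedness of $N$ implies (V), and (V) implies (2) by Lemma 6.1. ∎

## 7. Proof of Theorem C

We construct a group with planes that are very nearly abelian but comparatively far from every abelian plane. We then build UR sets that follow such a plane for many scales.

**The group.** Fix an integer $M>2q$. Let $V_1$ have orthonormal basis $X_0,\dots,X_{M-1},Y_0,\dots,Y_{M-1}$. Put
$$V_2=\Lambda^2V_1\Big/\operatorname{span}\Big\{\sum_{i+j=l}X_i\wedge Y_j:\ 0\le l<M\Big\},$$
and let $[u,v]$ be the class of $u\wedge v$. This defines a Carnot group of step two.

Independent vectors $u,v\in V_1$ commute only if $u\wedge v=\sum_{i+j<M}c_{i+j}X_i\wedge Y_j$ for some numbers $c_l$. If $l$ is the largest index with $c_l\ne0$, this bivector has rank $2(l+1)$. Since $u\wedge v$ has rank $2$, we must have $l=0$. So the only abelian $2$-plane in $V_1$ is $\operatorname{span}(X_0,Y_0)$. Consequently, the $1$-Lipschitz function $\psi(p)=\langle\pi p,X_1\rangle$ is constant on every horizontal $2$-plane.

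**The building blocks.** For large $n$, put
$$\tau=n^{-2/M},\qquad u=\sum_i\tau^iX_i,\qquad v=\sum_i\tau^iY_i,\qquad\Lambda z=z_1u+z_2v\quad(z\in\mathbb R^2).$$
Then $|z|\le|\Lambda z|\le2|z|$. The defining relations give $|[u,v]|\lesssim\tau^M=n^{-2}$.

Let $\lambda=\frac12(1-\frac1n)$, so that $\lambda^j\sim2^{-j}$ for $0\le j\le n$. For a word $w=(w_0,\dots,w_{n-1})$ with letters in $\{\pm\frac12\}^2$, put
$$z_w=\sum_j\lambda^jw_j\in\mathbb R^2,\qquad x_w=(\Lambda w_0)\cdot(\lambda\Lambda w_1)\cdots(\lambda^{n-1}\Lambda w_{n-1})\in G.$$
Suppose $w$ and $w'$ first differ in position $j$. Summing a geometric series gives
$$|z_w-z_{w'}|\ge\lambda^j/n+\lambda^n.$$
The common initial factors cancel in $x_w^{-1}x_{w'}$, so
$$x_w^{-1}x_{w'}=\Lambda(z_{w'}-z_w)+t\,[u,v],\qquad|t|\lesssim\lambda^{2j}.$$
The second-layer part has homogeneous norm $\lesssim\lambda^j/n$. Therefore
$$|z_w-z_{w'}|\le d(x_w,x_{w'})\lesssim|z_w-z_{w'}|.\tag{7.1}$$

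Let $A_n$ be the union of the closed discs $B(z_w,\lambda^n/10)$. The discs whose words share a given prefix of length $j$ have total area $\sim4^{-j}$, and their union has diameter $\lesssim2^{-j}$. So $A_n$ is $2$-regular, uniformly in $n$. Define
$$f(z_w+\zeta)=x_w\cdot(\zeta_1X_0+\zeta_2Y_0),\qquad|\zeta|\le\lambda^n/10.$$
This map is an isometry on each disc. By (7.1) it is bi-Lipschitz on $A_n$, uniformly in $n$. Put $E_n=f(A_n)$.

**The lower bound.** On the disc of $E_n$ with word $w$, the function $\psi$ equals $\tau(z_w)_1$. Let $x\in E_n$ and $0\le j<n$, and let $C2^{-j}\le r\le2C2^{-j}$ for a large fixed $C$. Then $B(x,r)$ contains all discs whose first $j$ letters agree with those of the disc containing $x$.

Changing the sign of the first coordinate of $w_j$ pairs off these discs, and changes $\psi$ by $\tau\lambda^j$. Hence
$$\int_{B(x,r)\cap E_n}|\psi-c|\,d\mathcal H^2\gtrsim\tau r^3\quad\text{for every constant }c.$$
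Since $\psi$ is $1$-Lipschitz and constant on horizontal planes, $\beta_{\rm hor}(x,r)\gtrsim\tau$. Thus the Carleson constant of $\beta_{\rm hor}^{\,q}$ on $E_n$ is
$$\gtrsim n\tau^q=n^{1-2q/M},$$
which tends to infinity.

**A single set.** For a small $c>0$ and a large $n_0$, put
$$E=\{0\}\cup\bigcup_{n\ge n_0}\delta_{2^{-n}}\big(X_0\cdot\delta_cE_n\big).$$
The $n$-th piece lies in $B(2^{-n}X_0,2^{-n}/10)$. Hence $E$ is bi-Lipschitz equivalent to the compact $2$-regular planar set $\{0\}\cup\bigcup_{n\ge n_0}2^{-n}((1,0)+cA_n)$, and so $E$ is UR. It contains a translated and dilated copy of every $E_n$ with $n\ge n_0$. Therefore $\beta_{\rm hor}^{\,q}$ is not Carleson on $E$. ∎
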